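\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{ithm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mW}{\mathcal{W}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\gen}{genus}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Curves on generic Kummer varieties]{On the genus of curves on Kummer varieties and symmetric powers of generic abelian varieties}
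\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Pirola, a curve on the Kummer variety of a very general complex abelian variety of dimension $g$ has geometric genus at least $g-2$. We prove that the genus is at least exponential in $g$, and that the same holds for curves on the $d$-th symmetric power when $d\leq g/4$. Both results come from a statement valid in every characteristic, which turns any lower bound for the gonality of curves on generic abelian varieties into an exponential lower bound for the genus of their quotients of small degree. The proof follows a finite correspondence through a tower of degenerations of toric rank one.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper concerns the least genus of a curve on the Kummer variety $A/{\pm1}$, or on a symmetric power $\Sym^dA$, of a generic abelian variety $A$ of dimension $g$. Pirola \cite{P1} proved the lower bound $g-2$ for the Kummer variety. The evident curves, cut out by theta divisors, have genus of factorial size. We show that the least genus grows at least exponentially. A curve on one of these quotients has a cover of small degree which maps to $A$. That cover may have any number of branch points, so no lower bound for the genus of curves on $A$ itself implies such a result.

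Let $A$ be a nonzero abelian variety over an algebraically closed field, and let $B$ be a smooth projective connected curve. By a {\em correspondence of degree at most $d$} from $B$ to $A$ we mean a diagram
\[ B\stackrel{\pi}{\longleftarrow} C\stackrel{f}{\longrightarrow} A, \]
where $C$ is a nonempty smooth projective curve, possibly disconnected, $\pi$ is finite of total degree at most $d$, and $f$ is nonconstant on each component of $C$. Let $h_d(A)$ be the least genus of a curve $B$ admitting such a correspondence. This number is unchanged by isogenies. By spreading out, it is also unchanged by extensions of algebraically closed fields.

Call a principally polarized abelian variety of dimension $g$ {\em generic} if its moduli point lies on no proper closed subset of $\mA_g$ defined over the prime field. Over $\CC$, a very general one is generic. Once the characteristic is fixed, $h_d$ takes the same value $h_d(g)$ on all generic abelian varieties of dimension $g$. The inequality $h_d(g)\geq1$ says that every curve on them has gonality greater than $d$. We prove the following.

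\begin{ithm}
\leavevmode
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item In any characteristic, let $d,n\geq1$ be integers with $h_d(n)\geq1$. Then
\[ h_d(g)\ \geq\ \frac{2^{(g-n)/2}}{6d^2}\qquad\text{for all } g\geq n. \]
\item Let $A$ be a generic complex principally polarized abelian variety of dimension $g\geq3$. Every integral curve on $A/{\pm1}$ has geometric genus at least $2^{(g-11)/2}$. If $2\leq d\leq g/2$, every integral curve on $\Sym^dA$ has geometric genus at least $2^{g/2-d}/(6d^2)$.
\end{enumerate}
\end{ithm}

So for fixed $d$, the function $g\mapsto h_d(g)$ grows exponentially as soon as it is nonzero. By isogeny invariance, part (ii) also holds for very general complex abelian varieties of any polarization type. The bound for Kummer varieties exceeds Pirola's from $g=20$ on. We do not determine the exact order of growth: intersecting $g-1$ translates of the theta divisor gives only the upper bound $1+(g-1)g!/2$.

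The vanishing of $h_d(g)$, that is, the gonality, was studied in \cite{P1}, \cite{AP}, \cite{V} and \cite{Mart}. We use the results of \cite{P1} and \cite{Mart} to deduce (ii) from (i). For $d=1$ and $g\geq4$, Pirola \cite{P2} proved $h_1(g)>g(g-1)/2$ over $\CC$; see \cite{Al} for a recent use of this bound. Engel and Schreieder \cite{ES}, building on \cite{EGS}, gave an exponential lower bound for the {\em degree} of a curve on a generic abelian variety. This does not bound the genus, since multiplication by an integer raises the degree without raising the genus. Degenerations of toric rank one and their extension classes were applied to curves on generic Jacobians by Bardelli and Pirola \cite{BP} and by Marcucci \cite{Marc}.

We iterate such degenerations. At each step a correspondence reduces to several correspondences to an abelian variety of one dimension less, and the total genus of the base curves does not increase. On the covering curves we keep track of points, called marks, whose images differ by integral combinations of the extension classes met so far (Definition \ref{marking}). Most marks split into two at the next step (Proposition \ref{reduction}), and this produces exponentially many of them (Proposition \ref{growth}). On the other hand, the two halves of a mark lie in one fiber of the cover, apart from a number of exceptions which is bounded by the genus of the base. As a fiber has at most $d$ points, this bounds the number of marks (Proposition \ref{bound}).

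\subsection*{Notation}

All group laws are written additively. A {\em valued field} $K$ is an algebraically closed field which is complete for a nontrivial real valuation. Its valuation ring is $\mO$ and its residue field is $k$. For a variety $V$ over $K$ we write $V^{\an}$ for the Berkovich analytification. We write $b_1$ for the first Betti number of a topological space.

\section{Review of some non-archimedean geometry}\label{review}

We collect the facts on analytic curves and on uniformization that will be used. General references are \cite{Be}, Chapters 4 and 6, \cite{BPR}, and \cite{ABBR}, \S\S3--4. Throughout, $K$ is a valued field.

\subsection{Analytic curves}\label{curves}

Let $C$ be a smooth projective connected curve over $K$. A point $v\in C^{\an}$ of type 2 has a residue curve $C_v$, which is smooth, projective and connected over $k$. The branches (tangent directions) of $C^{\an}$ at $v$ are in bijection with $C_v(k)$. We have the genus formula
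\begin{equation}\label{genusformula}
\gen(C)=b_1(C^{\an})+\sum_{v\text{ of type }2}\gen(C_v).
\end{equation}

Let $S$ be a nonempty finite set of points of type 2. There is a skeleton $\Gamma\subset C^{\an}$ having the points of $S$ among its vertices. It is a finite connected graph onto which $C^{\an}$ deformation retracts. A connected component $U$ of $C^{\an}\setminus S$ is either an open disc attached at one point of $S$, or the inverse image of a component of $\Gamma\setminus S$ under the retraction. An {\em end} of $U$ is a branch at a point of $S$ which points into $U$. Thus $U$ has finitely many ends, and at least one.

\begin{lemma}\label{ends}
At most $b_1(C^{\an})+|S|-1$ components of $C^{\an}\setminus S$ have more than one end.
\end{lemma}

\begin{proof}
Let $u$ be their number. They correspond to components of $\Gamma\setminus S$. A component of $\Gamma\setminus S$ with $e\geq1$ ends has compactly supported Euler characteristic at most $1-e$. Hence $1-b_1(\Gamma)=\chi(\Gamma)\leq|S|-u$.
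\end{proof}

We also use the {\em maximum principle}. If $z$ is an invertible analytic function on a connected open subset of $C^{\an}$, then $\log|z|$ is harmonic, so it is constant if it attains a maximum or a minimum (\cite{Th}, \S2.3 and \S3.1).

\subsection{Finite morphisms}\label{finite}

Let $\pi:C\to B$ be a finite morphism of degree at most $d$ between smooth projective curves over $K$, with $B$ connected. The map $\pi:C^{\an}\to B^{\an}$ is open and closed, and its fibers have at most $d$ points. If $U\subset B^{\an}$ is connected and open, every component of $\pi^{-1}(U)$ therefore maps onto $U$, and there are at most $d$ such components.

The points $v$ above a point $t$ of type 2 are of type 2. For each of them $\pi$ induces a finite morphism $\pi_v:C_v\to B_t$, which describes the effect of $\pi$ on the branches at $v$. We have $\sum_{\pi(v)=t}\deg\pi_v\leq d$.

\subsection{Morphisms to abelian schemes}

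Let $\mA$ be an abelian scheme over $\mO$, with reduction map $\red:\mA_K^{\an}\to\mA_k$. Let $X$ be a topological covering of $C^{\an}$, with its induced analytic structure, and let $\varphi:X\to\mA_K^{\an}$ be a morphism. At a point $v\in X$ of type 2, the valuative criterion of properness gives a morphism $\varphi_v:X_v\to\mA_k$ from the residue curve. We call $v$ {\em special} if $\varphi_v$ is nonconstant.

\begin{lemma}\label{locconst}
\leavevmode
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item The special points lie above a finite subset of $C^{\an}$.
\item Away from the special points, $\red\circ\varphi$ is locally constant with values in $\mA_k(k)$.
\item Near a special point $v$, the value of $\red\circ\varphi$ along the branch $y\in X_v(k)$ is $\varphi_v(y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The residue curve at a special point has positive genus, so (i) follows from (\ref{genusformula}).

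For the rest, let $x\in X$ and let $W$ be a strictly affinoid neighborhood of $x$. By Raynaud's theorem \cite{BL3} and semistable reduction \cite{BL1}, there is a semistable formal model $\mW$ of $W$, with smooth components, on which $\varphi$ extends to a morphism to the formal completion of $\mA$. On $W$ we then have $\red\circ\varphi=\varphi_k\circ\mathrm{sp}$, where $\mathrm{sp}:W\to\mW_k$ is the specialization map. Inverse images of closed sets under $\mathrm{sp}$ are open.

If $\mathrm{sp}(x)$ is a closed point, then $\red\circ\varphi$ is constant near $x$ and $x$ is not special. Otherwise $\mathrm{sp}(x)$ is the generic point of a component of $\mW_k$. This component is proper because $x$ is interior to $W$. So it is $X_x$, and $\varphi_k$ restricts to $\varphi_x$ on it. If $\varphi_x$ is constant, then $\red\circ\varphi$ is constant on the neighborhood $\mathrm{sp}^{-1}(X_x)$ of $x$. In either case the branch $y$ at $x$ points into $\mathrm{sp}^{-1}(y)$. This gives (ii) and (iii).
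\end{proof}

\subsection{Abelian varieties of toric rank one}\label{rankone}

Now let $k$ be any algebraically closed field, and let $K=k((\varpi^{\R}))$ be the field of Hahn series with real exponents. It is a valued field with value group $\R$ and residue field $k\subset\mO$.

Let $A'$ be a principally polarized abelian variety over $k$ and let $b\in A'(k)$. Through the polarization, $b$ defines an extension
\[ 0\longrightarrow\Gm\longrightarrow G\longrightarrow A'\longrightarrow0 \]
over $k$. We have a map
\[ \red:G_K^{\an}\longrightarrow (A'_K)^{\an}\longrightarrow A' \]
and a continuous map $\val:G_K^{\an}\to\R$. Over the inverse image of an open subset of $A'$ on which the torsor $G$ is trivialized, $\val$ is the valuation of the fiber coordinate. Both maps are homomorphisms on $G(K)$, and $(\val,\red):G(K)\to\R\times A'(k)$ is surjective.

Choose a point of $G(k)$ above $b$, and let $q\in G(K)$ be its translate by $\varpi\in\Gm(K)$. Then $\val(q)=1$ and $\red(q)=b$. We fix the sign of the extension class so that $(G,q)$ is a polarized degeneration datum. By the construction of Mumford and Raynaud (\cite{FC}, Chapter III; \cite{BL2}), there is a principally polarized abelian variety $A$ over $K$, of dimension $\dim A'+1$ and toric rank one, with
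\[ A^{\an}=G_K^{\an}/\Z q. \]
The quotient map is a topological covering with group $\Z$.

\begin{lemma}\label{nolift}
Assume that $A'$ is simple and that $b$ has infinite order.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item A nonconstant morphism from a smooth projective connected curve $C$ to $A$ does not lift to a morphism $C^{\an}\to G_K^{\an}$.
\item $A$ is simple.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By GAGA, the image of a lift is a complete algebraic curve in $G_K$. The differences of its points generate a nonzero abelian subvariety of $G_K$. This subvariety meets $\Gm$ in a finite group, so it maps by an isogeny onto the simple abelian variety $A'_K$. The extension $G_K$ then splits after pull-back by an isogeny, and $b$ has finite order.

(ii) Otherwise $A$ is isogenous to the product of two nonzero abelian subvarieties. Their toric ranks add up to one, so one of them has good reduction. By functoriality of the uniformization \cite{BL2}, its inclusion lifts to $G_K^{\an}$. Any curve on it then contradicts (i).
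\end{proof}

\section{Correspondences on degenerating abelian varieties}\label{degen}

Let $A'$ be a simple principally polarized abelian variety over an algebraically closed field $k$, and let $\Lambda'\subset A'(k)$ be a free abelian subgroup of finite rank $s\geq1$. We construct from $(A',\Lambda')$ a pair $(A,\Lambda)$ of one dimension more. Then we describe how correspondences to $A$ reduce to correspondences to $A'$.

\subsection{A degeneration with a group of sections}\label{step}

Choose a basis $b_1,\dots,b_{s-1},b$ of $\Lambda'$. Let $K,G,q,A$ be attached to $(A',b)$ as in \S\ref{rankone}. By Lemma \ref{nolift}, $A$ is simple. Choose $c_1,\dots,c_{s-1}\in G(K)$ such that $\red(c_i)=b_i$ and the real numbers $1,\val(c_1),\dots,\val(c_{s-1})$ are linearly independent over $\Q$. Put
\[ \wt\Lambda:=\Z c_1+\cdots+\Z c_{s-1}+\Z q\subset G(K),\qquad \Lambda:=\wt\Lambda/\Z q\subset A(K). \]
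Then $\Lambda$ is free of rank $s-1$, and
\begin{equation}\label{separate}
\val(\lambda)\notin\Z\quad\text{and}\quad\red(\lambda)\in\Lambda'\setminus\Z b\qquad\text{for all }\lambda\in\wt\Lambda\setminus\Z q.
\end{equation}

\subsection{Correspondences on the residue curves}\label{pieces}

Let $\mathcal X=(B,C,\pi,f)$ be a correspondence of degree at most $d$ to $A$. Let $\wt C\to C^{\an}$ be the pull-back of the covering $G_K^{\an}\to A^{\an}$, and let $\wt f:\wt C\to G_K^{\an}$ be the projection. We write $\val$ and $\red$ also for their composites with $\wt f$. The deck transformation $x\mapsto x+q$ adds $1$ to $\val$ and $b$ to $\red$.

We apply Lemma \ref{locconst} to $\wt C\to(A'_K)^{\an}$. The set $\wt\Sigma$ of special points is the inverse image of a finite set $\Sigma\subset C^{\an}$, whose points we also call special. For each $v\in\Sigma$ fix a lift $\wt v\in\wt\Sigma$. It gives a nonconstant morphism $f_v:C_v\to A'$, and the lift $\wt v+jq$ gives $f_v+jb$.

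A {\em piece} is a connected component of $C^{\an}\setminus\Sigma$. A {\em lifted piece} is a connected component of $\wt C\setminus\wt\Sigma$. On a lifted piece $\wt P$ the map $\red$ has a constant value $\red(\wt P)\in A'(k)$.

\begin{lemma}\label{piecelemma}
\leavevmode
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item A lifted piece $\wt P$ maps isomorphically onto a piece. Every component of $C^{\an}$ contains a special point.
\item If $\wt P$ has an end at $\wt v+jq$, given by the branch $y\in C_v(k)$, then
\[ f_v(y)=\red(\wt P)-jb. \]
\item If all ends of $\wt P$ are at the same point of $\wt\Sigma$, then $\val$ is constant on the closure of $\wt P$.
\item Above each component of $C^{\an}$ there is a lifted piece with ends at two different points of $\wt\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The space $\wt P$ is a covering of a piece, and its group is the stabilizer of $\wt P$ in $\Z q$. This stabilizer is trivial, because $\red(\wt P+jq)=\red(\wt P)+jb$ and $b$ has infinite order. A component of $C^{\an}$ without special points would be a piece. It would then lift to $G_K^{\an}$, contrary to Lemma \ref{nolift}(i).

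(ii) This is Lemma \ref{locconst}(iii).

(iii) By (i) and \S\ref{curves}, the closure of $\wt P$ is compact, and here it is $\wt P$ together with one point. Since $\red$ is constant on $\wt P$, the function $\val$ is there the valuation of an invertible analytic function. If $\val$ were not constant on the closure, its maximum or its minimum would be attained in $\wt P$. This contradicts the maximum principle.

(iv) Let $v$ be a special point on the given component. By Lemma \ref{nolift}(i) the covering is nontrivial over this component, so there is a path from $\wt v$ to $\wt v+jq$ for some $j\neq0$. The set $\wt\Sigma$ is closed and discrete. Consider the part of the path between its last visit to $\wt v$ and its next visit to $\wt\Sigma$. Its interior lies in a lifted piece of the required kind.
\end{proof}

Put $T:=\pi(\Sigma)$, a nonempty finite set of points of type 2 in $B^{\an}$. For $t\in T$ put $C_t:=\coprod C_v$, where $v$ runs through the points of $\Sigma$ above $t$. By \S\ref{finite}, the maps $\pi_v$ and $f_v$ form a correspondence
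\[ \mathcal X_t:\quad B_t\longleftarrow C_t\longrightarrow A' \]
of degree at most $d$. We call the $\mathcal X_t$ the {\em reductions} of $\mathcal X$. By (\ref{genusformula}),
\begin{equation}\label{genusdrop}
\gen(B)\ \geq\ b_1(B^{\an})+\sum_{t\in T}\gen(B_t).
\end{equation}
In particular $h_d(A)\geq h_d(A')$.

\subsection{Reduction of markings}

\begin{definition}\label{marking}
A {\em marking} of $\mathcal X$ is a finite set $M\subset C(K)$ such that
\[ f(x)-f(x')\in\Lambda\setminus\{0\} \]
whenever $x\neq x'$ are elements of $M$ on the same component of $C$. Its elements are called {\em marks}. Markings of correspondences to $A'$ are defined in the same way, using $\Lambda'$.
\end{definition}

Fix a marking $M$. Let $x\neq x'$ be marks on one component, with any lifts $\wt x,\wt x'\in\wt C$. Then $\wt f(\wt x)-\wt f(\wt x')\in\wt\Lambda\setminus\Z q$, so (\ref{separate}) gives
\begin{equation}\label{apart}
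\val(\wt x)-\val(\wt x')\notin\Z,\qquad \red(\wt x)-\red(\wt x')\in\Lambda'\setminus\Z b.
\end{equation}
A mark $x$ is a point of type 1, so it lies in a piece $P(x)$. By the second part of (\ref{apart}), {\em distinct marks lie in distinct pieces}.

Note that $\val$ induces a map $C^{\an}\to\R/\Z$. We consider the following three conditions on a mark $x$.
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item No special point on the component of $x$ has the same value of $\val$ in $\R/\Z$ as $x$.
\item The piece $P(x)$ does not meet $\pi^{-1}(T)$.
\item The component of $B^{\an}\setminus T$ containing $\pi(x)$ has only one end.
\end{enumerate}
We call $x$ {\em regular} if all three hold, and {\em exceptional} otherwise.

Choose a lifted piece $\wt P$ above $P(x)$. If $x$ satisfies (a), then by Lemma \ref{piecelemma}(iii) we can choose two ends of $\wt P$ at different points of $\wt\Sigma$. If not, we choose one end of $\wt P$. Each chosen end is a branch at a special point, hence gives a point of $\coprod_{v\in\Sigma}C_v(k)$. We call these points the {\em children} of $x$.

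\begin{proposition}\label{reduction}
\leavevmode
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item The points so chosen are pairwise distinct, and those lying on $C_t$ form a marking of $\mathcal X_t$.
\item If a component of $C$ carries $r$ marks and $N$ special points, then these marks have at least $2r-N$ children.
\item A regular mark has two children. The children of all regular marks in one fiber of $\pi$ lie in a single fiber of a single map $C_t\to B_t$.
\item If $h_d(A')\geq1$, there are at most $2d\cdot\gen(B)$ exceptional marks.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Let $y,y'$ come from two different chosen ends and lie on the same curve $C_v$. It suffices to show that $f_v(y)-f_v(y')\in\Lambda'\setminus\{0\}$. If they come from the same mark, the two ends are at different lifts of $v$. By Lemma \ref{piecelemma}(ii), the difference is then a nonzero multiple of $b$. If they come from different marks, both marks lie on the component containing $v$. The difference then lies in $\Lambda'\setminus\Z b$, by Lemma \ref{piecelemma}(ii) and (\ref{apart}).

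(ii) By the first part of (\ref{apart}), at most $N$ of the $r$ marks fail (a). These have one child and the others have two.

(iii) The first statement follows from (a). Let $x$ be regular, and let $U$ be the component of $B^{\an}\setminus T$ containing $\pi(x)$. By (c) it has a unique end, say the branch $\beta\in B_t(k)$ at $t\in T$. By (b) we have $\pi(P(x))\subset U$, so $\pi$ sends every end of $P(x)$ to this branch. Hence the children of $x$ lie in the fiber of $C_t\to B_t$ above $\beta$. The pair $(t,\beta)$ depends only on $\pi(x)$.

(iv) As in (ii), at most $|\Sigma|$ marks fail (a). Since distinct marks lie in distinct pieces, at most $|\pi^{-1}(T)\setminus\Sigma|$ marks fail (b). Together these are at most $|\pi^{-1}(T)|\leq d|T|$ marks.

Suppose that $x$ satisfies (b) but not (c). Then $P(x)$ is a connected component of $\pi^{-1}(U)$, where $U$ is a component of $B^{\an}\setminus T$ with more than one end. By \S\ref{finite} and Lemma \ref{ends}, there are at most $d\bigl(b_1(B^{\an})+|T|-1\bigr)$ such pieces, and each contains at most one mark.

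The number of exceptional marks is therefore at most $2d\bigl(b_1(B^{\an})+|T|\bigr)$. Finally, each $B_t$ has positive genus because $h_d(A')\geq1$. So (\ref{genusdrop}) gives $b_1(B^{\an})+|T|\leq\gen(B)$.
\end{proof}

\begin{remark}
The bound in (iv) involves neither the genus of $C$ nor the degree of $f(C)$. This is why we need no control of the branch locus of $\pi$.
\end{remark}

\section{Proof of the main results}

Fix $d$ and $n$ with $h_d(n)\geq1$. Let $g\geq n$ and put $m:=g-n$. Let $A_0$ be a generic principally polarized abelian variety of dimension $n$. It is simple: Lemma \ref{nolift}, applied repeatedly to an elliptic curve, gives simple examples in every dimension, and abelian subvarieties specialize. After enlarging the ground field we can choose a free subgroup $\Lambda_0$ of rank $m$ in the group of points of $A_0$.

Applying \S\ref{step} repeatedly, we obtain pairs
\[ (A_0,\Lambda_0),\ (A_1,\Lambda_1),\ \dots,\ (A_m,\Lambda_m). \]
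Here $A_i$ is simple and principally polarized of dimension $n+i$, and $\Lambda_i$ has rank $m-i$. By (\ref{genusdrop}), $h_d(A_i)\geq1$ for all $i$.

Put $h:=h_d(A_m)$, and choose a correspondence of degree at most $d$ from a curve of genus $h$ to $A_m$. Let $\mathcal S_0$ consist of this correspondence. For $0\leq j<m$, let $\mathcal S_{j+1}$ be the family of all reductions of the members of $\mathcal S_j$. So $\mathcal S_j$ is a finite family of correspondences of degree at most $d$ to $A_{m-j}$, and (\ref{genusdrop}) gives
\begin{equation}\label{total}
\sum_{(B,C,\pi,f)\in\mathcal S_j}\gen(B)\leq h\qquad(0\leq j\leq m).
\end{equation}
A marking of $\mathcal S_j$ is a marking of each of its members.

\subsection{Producing marks}

\begin{proposition}\label{growth}
For $0\leq j\leq m$, the family $\mathcal S_j$ has a marking with at least $2^{j/2}$ marks.
\end{proposition}

\begin{proof}
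For integers $r\geq1$ put $w(r):=(r+1)/2$, except that $w(2):=\sqrt2$. The function $w$ is increasing, and
\[ \tfrac{\sqrt2}{3}(r+1)\leq w(r)\leq r. \]
We use only markings in which every component of every curve $C$ has a mark. The {\em weight} of such a marking is the sum of $w(r)$ over these components, where $r$ is the number of marks on the component. One point on each component gives a marking of $\mathcal S_0$ of weight at least $1$. It thus suffices to pass from a marking of $\mathcal S_j$ to a marking of $\mathcal S_{j+1}$ of at least $\sqrt2$ times the weight.

Definition \ref{marking} imposes no condition between different components, so we may treat one component at a time. Suppose it has $r$ marks and special points $v_1,\dots,v_N$. We have $N\geq1$ by Lemma \ref{piecelemma}(i). We must place $r_i\geq1$ marks on each $C_{v_i}$ so that
\[ \sum_{i=1}^N w(r_i)\geq\sqrt2\,w(r). \]

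Suppose first that $r=N=1$. By Lemma \ref{piecelemma}(iv), some lifted piece has ends at two different lifts of $v_1$. By Lemma \ref{piecelemma}(ii), these ends give two points of $C_{v_1}$ whose images differ by a nonzero multiple of $b$. Take them as marks; then $w(2)=\sqrt2\,w(1)$.

In all other cases take the children as marks, and add one arbitrary point on each $C_{v_i}$ which has no child. By Proposition \ref{reduction}(i) and (ii), this is a marking with $\sum_i(r_i+1)\geq2r$. If $r\geq3$, then
\[ \sum_iw(r_i)\ \geq\ \frac{2\sqrt2}{3}\,r\ \geq\ \sqrt2\cdot\frac{r+1}{2}=\sqrt2\,w(r). \]
If $r\leq2$, we need only $\sum_iw(r_i)\geq2$. This is clear when $N\geq2$. When $N=1$ and $r=2$, we have $r_1\geq3$ and so $w(r_1)\geq2$.
\end{proof}

\subsection{Bounding the number of marks}

Let $L$ be the integer with $2^{L-1}\leq d<2^L$.

\begin{proposition}\label{bound}
If $0\leq j\leq m-L$, every marking of $\mathcal S_j$ has at most $2dLh$ marks.
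\end{proposition}

\begin{proof}
Let $M_0$ be the given marking. For $0\leq i<L$, let $M_{i+1}$ be the marking of $\mathcal S_{j+i+1}$ formed by the children of $M_i$. By Proposition \ref{reduction}(iv) and (\ref{total}), each of $M_0,\dots,M_{L-1}$ contains at most $2dh$ exceptional marks.

Let $x\in M_0$, and count $x$ as one of its own descendants. Suppose that all descendants of $x$ in $M_0,\dots,M_{L-1}$ are regular. By Proposition \ref{reduction}(i) and (iii) and induction on $i\leq L$, the mark $x$ then has $2^i$ descendants in $M_i$, and they lie in one fiber of one member of $\mathcal S_{j+i}$. For $i=L$ this is impossible, since a fiber has at most $d<2^L$ points.

So every element of $M_0$ has an exceptional descendant in one of $M_0,\dots,M_{L-1}$. Distinct marks have no common descendant, by Proposition \ref{reduction}(i). Hence $|M_0|\leq L\cdot2dh$.
\end{proof}

If $m\geq L$, Propositions \ref{growth} and \ref{bound} with $j=m-L$ give
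\begin{equation}\label{main}
h_d(A_m)\ \geq\ \frac{2^{(g-n-L)/2}}{2dL}.
\end{equation}
If $m<L$, this inequality holds as well, because $h_d(A_m)\geq1$.

\subsection{Passing to the generic abelian variety}

\begin{lemma}\label{semicont}
Every principally polarized abelian variety $A$ of dimension $g$ over an algebraically closed field satisfies $h_d(A)\leq h_d(g)$, where $h_d(g)$ is taken in the same characteristic.
\end{lemma}

\begin{proof}
The space $\mA_g$ is irreducible in every characteristic (\cite{FC}, IV.5.10). Take a point corresponding to $A$ on a fine moduli space with level structure. Choose a discrete valuation ring which dominates its local ring and has the same fraction field. Complete, pass to the algebraic closure, and complete again. We obtain an abelian scheme $\mA$ over the valuation ring of a valued field $K$, such that $\mA_K$ is generic and $\mA_k$ is a base change of $A$.

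Let $(B,C,\pi,f)$ be a correspondence of degree at most $d$ to $\mA_K$; we may assume that $C$ is connected. If $f$ had no special point, then by Lemma \ref{locconst} the image of $C^{\an}$ would lie in one residue class. This is an open polydisc, so $f$ would be constant. Hence there is a special point $v$. With $t=\pi(v)$, the diagram $B_t\leftarrow C_v\to\mA_k$ is a correspondence of degree at most $d$, and $\gen(B_t)\leq\gen(B)$ by (\ref{genusformula}).
\end{proof}

By this lemma, $h_d(g)$ is at least the right side of (\ref{main}). Since $L\cdot2^{L/2}\leq3\cdot2^{L-1}\leq3d$, we obtain part (i) of the Theorem.

\subsection{Kummer varieties and symmetric powers}

We now work over $\CC$, and use two known results.
\begin{itemize}
\item (Pirola \cite{P1}) A generic abelian variety of dimension at least $3$ contains no curve of gonality at most $2$.
\item (Martin \cite{Mart}) For $d\geq3$, a generic abelian variety of dimension at least $2d-2$ contains no curve of gonality at most $d$.
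\end{itemize}
The gonality here is that of the normalization, and it does not increase when a curve is replaced by its image under a nonconstant map. Thus $h_2(3)\geq1$, and $h_d(2d)\geq1$ for all $d\geq2$.

Let $A$ be generic of dimension $g\geq3$, and let $B$ be the normalization of an integral curve on $A/{\pm1}$. Normalizing a component of its inverse image in $A$ gives a correspondence of degree at most $2$ from $B$ to $A$. Lemma \ref{semicont} and (\ref{main}), with $n=3$ and $d=L=2$, give
\[ \gen(B)\ \geq\ h_2(g)\ \geq\ \frac{2^{(g-5)/2}}{8}=2^{(g-11)/2}. \]

Next let $B$ be the normalization of an integral curve on $\Sym^dA$, with $2\leq d\leq g/2$. Pull back to $B$ the finite map $A\times\Sym^{d-1}A\to\Sym^dA$, whose fibers have at most $d$ points. Each reduced irreducible component dominating $B$ has degree at most $d$ over $B$. At least one of these components maps nonconstantly to $A$, since $B\to\Sym^dA$ is nonconstant. Its normalization is a correspondence of degree at most $d$ from $B$ to $A$. Part (i) with $n=2d$ then gives $\gen(B)\geq2^{g/2-d}/(6d^2)$, which completes the proof of part (ii).

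\end{document}
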